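\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\PP{{\mathbb P}}
\newcommand\fg{{\mathfrak g}}
\newcommand\cO{{\mathcal O}}
\newcommand\cK{{\mathcal K}}
\newcommand\cH{{\mathcal H}}
\newcommand\cF{{\mathcal F}}
\newcommand\PU{{\rm PU}}
\newcommand\dbar{\bar\partial}
\newcommand\ddbar{\partial\bar\partial}
\newcommand\hM{\widehat M}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\re{Re}

\begin{document}

\title{Finiteness of fibrations of given genus on complex two-ball quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
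\thanks{Key words: Complex ball quotients, fibrations, commensurability, variations of Hodge structure.
{\it Mathematics subject classification: Primary 14D06, 14J29, 22E40, 32J15}}
\maketitle

\noindent{\bf Abstract} {\it For every $g$, the fibrations of genus $g$ on smooth compact two-ball quotients are finite in number up to \'etale base change. Consequently, the two-ball quotients covered by curves of bounded genus fall into finitely many commensurability classes. Nothing is assumed about arithmeticity, the injectivity radius, the base curve or the singular fibers.}

\section{Introduction}

A {\it ball quotient\/} in this article is a compact surface $X=\Gamma\backslash B$, where $B\subset\C^2$ is the unit ball and $\Gamma$ is a torsion-free lattice in $G=\PU(2,1)$. A {\it fibration\/} is a surjective holomorphic map to a smooth curve with connected fibers, and its genus is that of a general fiber.

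Fibrations are one of the few sources of algebro-geometric information on ball quotients. The classical examples come from the work of Livn\'e \cite{Li} and Deligne--Mostow \cite{DM}. Cartwright, Koziarz and Yeung \cite{CKY} showed that the Albanese fibration of the Cartwright--Steger surface has genus $19$ and that its singular fibers are not totally geodesic, which answered a question of Mok. For later work on this example, and on examples of genus $4$, see \cite{KY} and \cite{BSS}. In general, such a fibration is never a submersion (see \cite{KM}), and Kapovich \cite{Ka} studied the normal subgroup of $\Gamma$ which it defines.

It is natural to ask how many fibrations of a given genus there are. One example yields infinitely many by \'etale base change, so the volume and the base cannot be bounded. Hence neither Wang's finiteness theorem for lattices \cite{Wa} nor the Arakelov--Parshin theorem applies. Arithmetic counting does not suffice either: $G$ has non-arithmetic lattices, and it is not known whether they form finitely many commensurability classes, cf.\ \cite{DPP}. We prove that base change is the only source of infinite families.

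The {\it fiber group\/} of a fibration of $X$ is the image in $\Gamma$ of the fundamental group of a general fiber. The base is regarded as an orbifold, with cone points under the multiple fibers. Two fibrations are {\it equivalent\/} if they become isomorphic after pulling back to finite orbifold coverings of their bases.

\bigskip
\noindent{\bf Main Theorem} {\it Let $g\geqslant2$.
\begin{itemize}
\item[(a)] The fiber groups of all fibrations of genus $g$ on all ball quotients form finitely many conjugacy classes in $G$.
\item[(b)] These fibrations form finitely many equivalence classes.
\item[(c)] There are finitely many lattices in $G$ such that the fundamental group of any ball quotient covered by curves of geometric genus at most $g$ is conjugate into one of them. In particular, such surfaces form finitely many commensurability classes.
\end{itemize}}

\medskip
\noindent{\bf Corollary} {\it Let $X_i$ be a sequence of pairwise incommensurable ball quotients. Then the Seshadri constant of $K_{X_i}$ at a very general point tends to infinity. If $X_i$ fibers over a curve of genus $b_i$, then the genus of the fibration tends to infinity and $b_i/c_2(X_i)\to0$.}

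\medskip
The analogous statement for closed hyperbolic three-manifolds is false: surface bundles with a fixed fiber form infinitely many commensurability classes, cf.\ \cite{CSW}. It holds for arithmetic bundles, by Biringer--Souto \cite{BS} under a bound on the injectivity radius and by Cheetham-West, Lee and Miller \cite{CLM} in general. These are the closest earlier results known to us. Our proof uses no arithmetic, and it is not effective.

Suppose that there are infinitely many fiber groups. In \S\ref{sec:limits} we pass to geometric limits, as in \cite{BS}, and show that they are still fibered. In \S\ref{sec:cusps} a weighted Bochner formula shows that they have no cusps. They then form a compact space, which carries an invariant measure in the sense of \cite{ABB}. Each limit must have a nonzero infinitesimal deformation along which all the fibers persist, and \S\ref{sec:hodge} shows that almost no limit has one. The main point there is that the variation of the inflection points of the fibers splits the Hodge filtration on the space of such deformations, holomorphically and without poles at the singular fibers. The proof is completed in \S\ref{sec:proof}.

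\section{Basic facts}

\subsection{}
We give $B$ the K\"ahler form $\omega=-\frac i2\ddbar\log(1-|x|^2)$, and hyperbolic Riemann surfaces the metric induced by $|dt|/(1-|t|^2)$. Holomorphic maps between these spaces do not increase distances. We write $T$, $\Omega$ and $K$ for the tangent, cotangent and canonical bundles. In a unitary frame the curvature of $T$ is, up to a positive factor,
\begin{equation}\label{eq:curv}
\Theta_{j\bar k}v=-\delta_{jk}v-v_ke_j .
\end{equation}
So $T$ is Griffiths negative and $\Omega$ is Nakano positive.

We regard $\fg=\mathfrak{sl}_3(\C)$, with its real form $\mathfrak{su}(2,1)$, as the Lie algebra of projective vector fields. A point $x\in B$ defines a positive Hermitian form on $\C^3$, and so a Hilbert--Schmidt norm $|\cdot|_x$ on $\fg$. This norm varies at most exponentially with the distance.

We also use the Siegel model $\{(z,w):u=\im w-|z|^2>0\}$, in which $\omega=-\frac i2\ddbar\log u$. A parabolic element fixing $\infty$ preserves $u$ and acts on $z$ by a Euclidean motion. If this motion is a nonzero translation, then $\cosh\dist(x,\gamma^nx)$ grows like $n^2$. Otherwise the element is conjugate to
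\begin{equation}\label{eq:screw}
(z,w)\mapsto(e^{i\vartheta}z,w\pm1),
\end{equation}
and it is called a {\it vertical translation\/} when $e^{i\vartheta}=1$.

\subsection{}\label{sec:fibergroup}
Let $X\to C$ be a fibration of genus $g$ with fiber group $N$. Its fibers have area $A=\pi(2g-2)/3$. The group $N$ is normal in $\Gamma$, and $\Gamma/N$ is the orbifold fundamental group of $C$, see \cite{X}. So $M=N\backslash B$ has a proper fibration $h$ of genus $g$ over the universal orbifold cover of $C$. There are two cases.

If $M$ is not compact, the base of $h$ is $\C$ or the unit disc, and no fiber is multiple. If $M$ is compact, the base is $\PP^1$ and at most two fibers are multiple. In that case we call the multiple fibers and $h^{-1}(\infty)$ the {\it excluded fibers}.

\subsection{}
Fix an origin $o\in B$ and a Margulis constant $\varepsilon_0$. A point of a quotient of $B$ is {\it thick\/} if no essential loop shorter than $\varepsilon_0$ passes through it. Each component of the complement of the thick part is either a tube around a closed geodesic or a cusp region with parabolic fundamental group.

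Let $N_n\subset G$ be torsion-free discrete groups with injectivity radius at $o$ bounded below. A subsequence converges in the Chabauty topology to a torsion-free discrete group $N$. Each compact subset of $N\backslash B$ then embeds in $N_n\backslash B$ for large $n$, by maps whose lifts converge smoothly to the identity.

\begin{lemm}\label{lem:relations}
Let $\gamma_1,\dots,\gamma_k\in N$, and let $\gamma_{j,n}\in N_n$ tend to $\gamma_j$. For large $n$, the assignment $\gamma_j\mapsto\gamma_{j,n}$ defines a homomorphism on $\langle\gamma_1,\dots,\gamma_k\rangle$.
\end{lemm}

\begin{proof}
By uniform discreteness each relation holds for large $n$. By Hilbert's basis theorem, finitely many relations cut out the same subset of $G^k$ as all of them.
\end{proof}

\subsection{}
Let $c:N\to\fg$ be a cocycle. A {\it primitive\/} of $c$ is a smooth map $\sigma:B\to\fg$ with $\sigma(\gamma x)=\Ad(\gamma)\sigma(x)+c(\gamma)$. The {\it periods\/} of a vector field or function $V$ are the differences $V-\gamma_*V$. Thus the vector field $x\mapsto\sigma(x)(x)$ has periods $c$. The next lemma is a weighted form of the rigidity theorem of Calabi and Vesentini \cite{CV}. Note that only the complex Hessian of the weight has to be bounded, and only from above.

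\begin{lemm}\label{lem:bochner}
Let $\psi\geqslant1$ be a smooth function on $M=N\backslash B$. Assume that, for some constant $C$,
\begin{itemize}
\item[(i)] $i\ddbar\psi\leqslant C\omega$,
\item[(ii)] $\psi(y)\leqslant C\psi(x)$ when $\dist(x,y)\leqslant1$,
\item[(iii)] the injectivity radius is at least $\psi^{-C}/C$.
\end{itemize}
If $c$ has a primitive $\sigma$ such that $x\mapsto\sup_{B(x,1)}|d\sigma|$ lies in $L^2(M,e^{-\varepsilon\psi})$ for every $\varepsilon>0$, then $c$ is a coboundary.
\end{lemm}

\begin{proof}
The form $\eta=\dbar(\sigma(x)(x))$ descends to $M$, and $|\eta|\leqslant C'|d\sigma|$. For small $\varepsilon$, the dual of $T$ with weight $e^{-\varepsilon\psi}$ is uniformly Nakano positive, by (i). So the Bochner--Kodaira curvature term is uniformly positive on $T$-valued $(0,1)$-forms. Since $M$ is complete, $\eta=\dbar Y$ with $Y\in L^2(e^{-\varepsilon\psi})$, see \cite[VIII.4]{Dem}. Then $V(x)=\sigma(x)(x)-Y(x)$ is a holomorphic vector field on $B$ with periods $c$.

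Let $s=(s^a_{jk})$ be the trace-free part of the Hessian $\partial_j\partial_kV^a$ in affine coordinates. It is the Lie derivative of the flat projective connection, so it is a tensor, and it vanishes exactly when $V\in\fg$. Hence $s$ descends to $M$. Apply Cauchy's estimate on $B(x,1)$ to the difference between $V$ and the projective field $\sigma(x)$. By (ii) and (iii) we get $s\in L^2(e^{-C_1\varepsilon\psi})$, with $C_1$ independent of $\varepsilon$.

View $s$ as a holomorphic $1$-form $\sum s_jdx_j$ with values in $\End T$. By \eqref{eq:curv} this bundle has curvature $-{\rm ad}(E_{jk})$, where $E_{jk}v=v_ke_j$, and its mean curvature is zero. The Bochner--Kodaira term is therefore
$$
-\sum_{j,k}\langle E_{jk}s_k,s_j\rangle+\sum_{j,k}\langle s_kE_{jk},s_j\rangle=0+|s|^2,
$$
because $s$ is trace-free and symmetric. The weight lowers this by at most a constant times $\varepsilon|s|^2$. For small $\varepsilon$ it follows that $s=0$, so that $V\in\fg$.
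\end{proof}

\section{Limits of fibrations}\label{sec:limits}

\subsection{}
Until the end of \S\ref{sec:hodge} we fix a sequence of fibrations of genus $g$, with $N_i$, $M_i$ and $h_i$ as in \S\ref{sec:fibergroup}. We assume that either no $M_i$ is compact, or all are compact and their volumes tend to infinity.

Choose base points in $M_i$ at which the injectivity radius is bounded below, and whose distance to the excluded fibers tends to infinity. Conjugate $N_i$ so that $o$ lies over the base point. Compose $h_i$ with an affine map so that $h_i(o)=0$ and $\sup_{B(o,1)}|h_i|=1$. A {\it limit\/} is a pair $(N,h)$ such that, for some such choice and along a subsequence, $N_i\to N$ and $h_i\to h$ locally uniformly on $B$. Then $h$ is a nonconstant holomorphic function on $M=N\backslash B$.

\begin{lemm}\label{lem:limits}
Every such choice of base points gives a limit along a subsequence. Every sequence of limits, based and normalized at points where the injectivity radius is bounded below, subconverges to a limit. Moreover, for any limit:
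\begin{itemize}
\item[(a)] The stabilizer in $N$ of a parabolic fixed point is abelian.
\item[(b)] Each level curve of $h$ in $M$ has area at most $A$ and finitely many irreducible components.
\item[(c)] Each component meets the thick part, and is the image of a proper holomorphic map from a Riemann surface of finite type.
\end{itemize}
\end{lemm}

\begin{proof}
The curves $\{h_i=0\}$ and $\{h_i=1\}$ have bounded area in each compact subset of $B$. By Bishop's theorem they subconverge to analytic curves. Off these curves the $h_i$ form a normal family by Montel's theorem, and they are bounded on $B(o,1)$. So they subconverge there to a holomorphic function, and then everywhere by the maximum principle. The area bound passes to the limit. Hence the same argument applies to a sequence of limits, and a diagonal argument shows that the result is a limit.

Two parabolic elements with a common fixed point move some point by less than $\varepsilon_0$. Their approximants lie in a torsion-free cocompact lattice, so they generate a cyclic group. This proves (a).

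Let $C$ be a component of $\{h=a\}$. Take a small ball centered on $C$ which meets no other component, and smooth fibers $F_i=\{h_i=a_i\}$ with $a_i\to a$. The area of $F_i$ in this ball is bounded below. For the hyperbolic metric of $F_i$, the total area is fixed and the $\delta$-thin part has area $O(\delta)$. So the ball contains a point of $F_i$ at which both the injectivity radius of $F_i$ and the derivative of $F_i\to M_i$ are bounded below. Taking the limit at these points gives a nonconstant holomorphic map $\Sigma\to C$, where $\Sigma$ is a hyperbolic surface of finite area. It extends over the punctures with trivial holonomy. At the other punctures it leaves every compact set, since it carries arbitrarily short essential loops. The extended map is thus proper, and its image is $C$.

The curve $C$ does not lie in a tube, where the squared distance to the core is bounded and strictly plurisubharmonic. It does not lie in a cusp region either, since the positive superharmonic function $u$ would then be constant on $C$, and $C$ would have zero area. So $C$ has a thick point. Its area is therefore bounded below by a universal constant, which bounds the number of components.
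\end{proof}

An end of a level curve is given by a holomorphic map $\varphi$ from the upper half-plane to $B$ with $\varphi(\tau+1)=\gamma\varphi(\tau)$ and $\gamma\neq1$. By the Schwarz lemma, $\gamma$ is parabolic and $\cosh\dist(x,\gamma^nx)=O(n)$. So $\gamma$ has the form \eqref{eq:screw}. The inequality $|z|^2<\im w$ and the Fourier expansions of $w\circ\varphi$ and $z\circ\varphi$ show that along the end
\begin{equation}\label{eq:ends}
\im w\to\infty,\qquad z\to z_0,\qquad\text{with } z_0=0\text{ if }e^{i\vartheta}\neq1 .
\end{equation}

\begin{lemm}\label{lem:screw}
No limit group contains a conjugate of \eqref{eq:screw} with $\vartheta/\pi$ irrational.
\end{lemm}

\begin{proof}
Suppose that $N$ does, and let $\Lambda$ be the stabilizer of $\infty$. Being abelian, $\Lambda$ lies in the group $\mathbb T$ of all maps $(z,w)\mapsto(e^{is}z,w+s')$ with $s,s'$ real. So it is cyclic, and we may take its generator to be $(e^{i\vartheta}z,w+1)$ with $\vartheta/\pi$ irrational. Put $\delta_U(z,w)=(\sqrt Uz,Uw)$. Then $\delta_U^{-1}\Lambda\delta_U\to\mathbb T$ as $U\to\infty$. Hence, for $R>2$ and $U_0$ large, the quotient by $\Lambda$ of
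$$
\mathcal R=\{1<|z|^2<(1-1/R)\im w,\ \im w>U_0\}
$$
embeds in $M$, and it leaves every compact set as $U_0\to\infty$. By \eqref{eq:ends}, any given level curve misses $\mathcal R$ when $U_0$ is large.

By Montel's theorem, along a sequence $U\to\infty$ the functions $h\circ\delta_U$ converge on $\{z\neq0\}$ to a holomorphic map to $\PP^1$. This map is $\mathbb T$-invariant, so it is a constant $a$. Put $\ell=\log(h-a)$, or $\ell=\log h$ if $a=\infty$. On $\mathcal R$ we can write
$$
\ell=j\log z-i\lambda w+\ell_0,\qquad j\in\Z,\quad\lambda\in\R,\quad\lambda\equiv j\vartheta\pmod{2\pi},
$$
with $\ell_0$ single-valued and $\Lambda$-invariant. The numbers $j$ and $\lambda$ do not depend on $R$. The average of $\ell_0$ over the torus $\mathbb T/\Lambda$ is constant. Since $\re\ell\circ\delta_U\to\pm\infty$, we have $(j,\lambda)\neq(0,0)$, and so $\lambda\neq0$ by irrationality. By Harnack's inequality, $U^{-1}\re\ell\circ\delta_U$ subconverges smoothly on $\{z\ne0\}$. The limit is $\mathbb T$-invariant, so it equals its average $\lambda\im w$.

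Now integrate $\omega\wedge\frac i2d\ell\wedge d\bar\ell$ over the quotient by $\Lambda$ of
$$
\{U<\im w<2U,\ \ 1/2<|z|^2/\im w<1-1/R\}.
$$
The result is $(\lambda^2+o(1))Ua_R$, where $a_R$ is the area of the annulus $1/2<|z|^2<1-1/R$ in the hyperbolic disc $\{w=i\}$. The function $\ell$ maps this region into a band of area $2\pi(|\lambda|+o(1))U$ in $\C/2\pi i\Z$. The coarea formula then gives $|\lambda|a_R\leqslant2\pi A$, which is false for large $R$.
\end{proof}

\subsection{}
A {\it vertical cusp\/} of $N$ is an orbit of points whose stabilizer $\Lambda$ contains a vertical translation. Normalize the generator of the vertical translations in $\Lambda$ to be $(z,w+1)$. The {\it horoball\/} of the cusp is $\{u>u_0\}$, where $u_0$ is the height at which this generator moves points by $\varepsilon_0/2$. The quotients of the horoballs by their stabilizers embed disjointly in $M$. We denote the complement by $M^\circ$.

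Put $\zeta=e^{2\pi iw}$, and adjoin to each horoball the divisor $\{\zeta=0\}$ modulo $\Lambda$. This gives a normal surface $\hM$ with one boundary curve $E=\C/\Lambda$ for each vertical cusp. As $\Lambda$ is abelian, it acts on $z$ through a finite group of rotations or an infinite cyclic group of translations. So $E$ is isomorphic to $\C$ or $\C^*$, and has infinite Euclidean area.

\begin{prop}\label{prop:structure}
The function $h$ extends holomorphically to $\hM$ and has compact level sets. It factors through a proper map $p:\hM\to D$ with connected fibers, onto an open Riemann surface. Each boundary curve is a finite cover of $D$ with finitely many branch points.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:screw} and \eqref{eq:ends}, each end of a level curve converges to a point of a boundary curve. So $h$ omits $0$ and $1$ near all but finitely many points of $E$. By the big Picard theorem \cite[\S6.3]{Ko} it extends there as a holomorphic map to $\PP^1$.

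Let $C$ be the part of a level curve in the horoball, and $\phi(s)\geqslant0$ the flux of $u$ through $C\cap\{u=s\}$. With a suitable normalization of the flux, Stokes' formula on $C\cap\{u<s\}$ gives
$$
\int\tfrac i2dz\wedge d\bar z=\phi(u_0)-\phi(s),\qquad\int\omega=\phi(u_0)/u_0-\phi(s)/s.
$$
Hence $\int_C\frac i2dz\wedge d\bar z\leqslant u_0A$. If $h|_E$ were a constant $a\in\PP^1$, the level curves for values tending to $a$ would accumulate on all of $E$, and this bound would fail. So $h|_E$ is not constant. Thus $h$ has no pole along $E$, and by Hartogs' theorem it is holomorphic on $\hM$.

The level sets are now compact, and $p$ is the Stein factorization. The map $E\to D$ is proper and nonconstant. Since $h|_E$ has finite fibers, it is a polynomial or a Laurent polynomial, and so it has finitely many critical points.
\end{proof}

Let $N_0$ be the image in $N$ of the fundamental group of a general fiber of $p|_M$. It is a finitely generated normal subgroup.

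\begin{lemm}\label{lem:noinv}
The group $N_0$ fixes no nonzero element of $\fg$. The same holds for the fiber group of any fibration on a ball quotient.
\end{lemm}

\begin{proof}
A fixed element gives a holomorphic section $Y$ of $T$ on each general fiber. Near a puncture $Y$ commutes with $\partial_w$, so it is a combination of $\partial_w$, $z\partial_w$, $\partial_z$ and $z\partial_z$, and it is bounded by \eqref{eq:ends}. If $Y\neq0$ on the fiber, then $\log|Y|$ is strictly subharmonic and bounded above, which is impossible.
\end{proof}

\section{Absence of cusps}\label{sec:cusps}

\begin{prop}\label{prop:nocusp}
No limit has a vertical cusp.
\end{prop}

The proof occupies \S\S\ref{sec:minimal}--\ref{sec:endcusp}. A cusp forces the base $D$ to be Euclidean. This provides a weight of quadratic growth for Lemma~\ref{lem:bochner}, whereas cocycles grow only exponentially.

\subsection{}\label{sec:minimal}
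Suppose that some limit has a vertical cusp. Define the complexity of a Riemann surface of genus $g'$ with $k$ punctures to be $3g'+k$. Call a limit {\it minimal\/} if it has a vertical cusp and, subject to this, the general fiber of $p|_M$ has least complexity.

\begin{lemm}\label{lem:minimal}
Let minimal limits $(N_n,h_n)$ converge to $(N',h')$. Then $(N',h')$ is minimal. The group $N'_0$ has a finite generating set whose approximants generate $(N_n)_0$ for large $n$. Each horoball of $N'$ is a limit of horoballs of $N_n$, and $h_n\to h'$ across the boundary curves in the coordinates $(z,\zeta)$.
\end{lemm}

\begin{proof}
The general fibers in $M_n$ are connected and unbounded. So $h'$ has a noncompact level curve in $M'$, and $N'$ has a vertical cusp.

Let $F'$ be a general fiber in $M'$, and let $F_n$ be general fibers in $M_n$ approaching a point of $F'$. As in the proof of Lemma~\ref{lem:limits}, a component $\Sigma$ of the Deligne--Mumford limit of the $F_n$ maps properly onto $F'$ after some punctures are filled. Pinching a curve or filling a puncture lowers the complexity. So does passing to the image under a proper map of degree greater than $1$, by the Riemann--Hurwitz formula. By minimality none of these occurs. Hence $F'$ has the type of $F_n$, and the holonomy representations of the $F_n$ converge to that of $F'$.

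The closure of a general fiber meets every boundary curve transversally, so its peripheral loops generate the vertical translations of all the cusps. This gives the convergence of the horoballs. The convergence of $h_n$ across $\{\zeta=0\}$ follows from the maximum principle.
\end{proof}

In this situation each compact subset of $\hM'$ is approximated in $\hM_n$. The fibers of $p'$ are compact and those of $p_n$ are connected. So the fibers of $p_n$ through the approximating sets stay close to fibers of $p'$.

Fix a minimal limit $(N,h)$ and one of its boundary curves $E$. The {\it foot\/} of a point of $M^\circ$ is the point itself. The foot of any other point of $\hM$ is the point of $\partial M^\circ$ vertically below it, or any such point on a boundary curve. Let $d(x)$ be the path distance in $M^\circ$ from a fixed point to the foot of $x$. Let $z_1,\dots,z_k$ be the local branches of the $z$-coordinates of the points of $E\cap p^{-1}(p(x))$. We claim the following, with bounds independent of $x\in M^\circ$.
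\begin{itemize}
\item[(U1)] The feet of all points of $p^{-1}(p(x))$ are at bounded distance from $x$ in $M^\circ$. The injectivity radius is bounded below on $M^\circ$.
\item[(U2)] If $d(x)$ is large, the $z_j$ have bounded derivatives near $x$. If also $x\in\partial M^\circ$, they have bounded derivatives along the vertical ray above $x$, in coordinates $(z,\zeta)$ with $z(x)=0$.
\end{itemize}
Indeed, a sequence of thick points violating the first bound in (U1) would contradict the preceding paragraph in the limit. Every fiber has a thick point, so (U1) follows. We can therefore take limits along any sequence in $M^\circ$. This shows that the $z_j$ have bounded oscillation on neighborhoods of fixed size of $x$ and of the closed ray above $x$. For large $d(x)$ these neighborhoods miss the finitely many fibers over which $E$ ramifies. Then (U2) follows from Cauchy's estimate.

\subsection{}\label{sec:weight}
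Let $y$ be the function $|z|$ on $E$, if $\Lambda$ acts by rotations about $0$, and $|\im z|$, if it acts by real translations. The function $\sum_jy(z_j)^2$ is defined on $D$ and smooth off a finite set. Alter it on a compact set to a smooth function $\Phi\geqslant0$, and pull it back to $\hM$.

The boundary of the horoball is a circle bundle over $E$ with fibers of bounded length. So (U1) gives $d\leqslant C(1+\sqrt\Phi)$ on $M^\circ$. By (U2), $\sqrt\Phi\leqslant C(1+d)$, and $\sqrt\Phi$ has bounded variation on vertical rays. Also by (U2), $i\ddbar\Phi\leqslant C\omega$ on $M^\circ$, while on the ray $z=0$
$$
i\ddbar\Phi\leqslant C(i\,dz\wedge d\bar z+i\,d\zeta\wedge d\bar\zeta)\leqslant C_2(\omega-i\ddbar u).
$$
The last expression is invariant, so this bound holds throughout the horoballs.

Let $\tilde u\geqslant0$ be a smooth function which vanishes on $M^\circ$, depends only on $u$ in the horoballs, and equals $u$ for $u\geqslant2u_0$. Put $\psi=1+\Phi+C_2\tilde u$. Then
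\begin{equation}\label{eq:weight}
i\ddbar\psi\leqslant C\omega,\qquad C^{-1}(1+d^2+\tilde u)\leqslant\psi\leqslant C(1+d^2+\tilde u).
\end{equation}
On a unit ball at height $u$, the function $d$ varies by $O(\sqrt u)$ and $u$ varies by a bounded factor. The injectivity radius decays at most like a power of $u$. So $\psi$ satisfies (i)--(iii) of Lemma~\ref{lem:bochner}.

\subsection{}
Let $c:N\to\fg$ be a cocycle. For $Y\in\fg$ put $c_Y(\gamma)=c(\gamma)+\Ad(\gamma)Y-Y$. By Lemma~\ref{lem:minimal} and compactness, there is an $R$ such that in every limit of $M$ based in $M^\circ$, the group $N'_0$ is generated by elements moving $o$ by less than $R$. For $x\in B$ over $M^\circ$, let
$$
m(x,Y)=\max\{|c_Y(\gamma)|_x:\gamma\in N,\ \dist(x,\gamma x)\leqslant R\}.
$$
We claim that, with $C$ independent of $x$, $Y$ and $Y'$,
\begin{gather}
|Y-Y'|_x\leqslant C\bigl(m(x,Y)+m(x,Y')\bigr),\label{eq:g1}\\
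|c_Y(\gamma)|_x\leqslant C\,m(x,Y)\quad\text{if }\dist(x,\gamma x)\leqslant R+10.\label{eq:g2}
\end{gather}
It suffices to check this along a sequence of points giving a limit $N'$. Then \eqref{eq:g1} follows from Lemma~\ref{lem:noinv} for $N'_0$. For \eqref{eq:g2}, let $\gamma\in N'$ and let $s$ be a generator of $N'_0$. Then $s'=\gamma s\gamma^{-1}$ is a word in the generators, and the approximants satisfy the same relation. So the right side of
\begin{equation}\label{eq:normal}
(1-\Ad(s'))c_Y(\gamma)=c_Y(s')-\Ad(\gamma)c_Y(s)
\end{equation}
is $O(m(x,Y))$. The elements $s'$ generate $N'_0$, and Lemma~\ref{lem:noinv} gives \eqref{eq:g2}.

Choose a maximal $1$-separated set in $M^\circ$ and lift it to $B$. At each of its points $x$ choose, equivariantly for the affine action, an element $Y_x$ minimizing $m(x,\cdot)$. For two such points at distance at most $5$, \eqref{eq:g1} and \eqref{eq:g2} bound both $m(x',Y_{x'})$ and $|Y_x-Y_{x'}|_x$ by $Cm(x,Y_x)$. Combine the $Y_x$ by a partition of unity, and extend the result to the horoballs so that it is eventually constant on vertical rays. This gives a primitive $\sigma$ of $c$ with
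$$
|d\sigma|\leqslant Ce^{Cd}(1+\tilde u)^C\leqslant C'e^{C'\sqrt\psi}.
$$

\subsection{}\label{sec:endcusp}
The volume of $\{d\leqslant s\}$ grows at most exponentially in $s$. By \eqref{eq:weight}, Lemma~\ref{lem:bochner} applies, and $H^1(N,\fg)=0$.

Let $N_1$ be a finitely generated group with $N_0\subset N_1\subset N$. By \eqref{eq:normal} and Lemma~\ref{lem:noinv}, a cocycle on $N_0$ has at most one extension to $N_1$. So the spaces $H^1(N_1,\fg)$ form a decreasing family of subspaces of the finite-dimensional space $H^1(N_0,\fg)$, with intersection $H^1(N,\fg)=0$. Hence $H^1(N_1,\fg)=0$ for some $N_1$. By Weil's theorem \cite{We}, every homomorphism $N_1\to G$ close to the inclusion is conjugate to it. By Lemma~\ref{lem:relations}, one of the original fiber groups then contains a conjugate of $N_1$, and so a parabolic element. This is impossible in a cocompact lattice, and Proposition~\ref{prop:nocusp} is proved.\qed

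\subsection{}\label{sec:K}
By Propositions~\ref{prop:structure} and~\ref{prop:nocusp}, the level sets of $h$ are compact in every limit. They are connected, because those of $h_i$ are. So $h:M\to D=h(M)\subset\C$ is a proper fibration, and its smooth fibers have genus $g$. The fibers are the maximal compact connected analytic subsets of $M$, so they are determined by $N$.

Over a small disc with boundary in the regular values, $h$ and $h_i$ have isotopic total spaces, and $h_i$ has no multiple fiber. So the fundamental group of this total space is generated by that of a smooth fiber. It follows that $N/N_0=\pi_1(D)$. From now on,
$$
p:N_0\backslash B\to\widetilde D
$$
denotes the pullback of $h$ to the universal cover of $D$.

The injectivity radius is bounded below uniformly over all points of all limits. Otherwise, base the limits at thick points of fibers passing through thinner and thinner points. The resulting limit would have a noncompact level curve. Hence the limit groups form a compact set $\cK$ in the Chabauty space, and $\cK$ is invariant under conjugation.

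\begin{lemm}\label{lem:measure}
There is a $G$-invariant probability measure $\mu$ on $\cK$.
\end{lemm}

\begin{proof}
Let $\Gamma_i$ be the lattice of the $i$-th fibration. Let $\mu_i$ be the image of the invariant probability measure on $\Gamma_i\backslash G$ under $\Gamma_i\gamma\mapsto\gamma^{-1}N_i\gamma$, and let $\mu$ be a weak limit. Gelander's theorem \cite{G} states that the measure of the groups with injectivity radius less than $\delta$ at $o$ tends to $0$ with $\delta$, uniformly over all invariant probability measures on discrete subgroups. So $\mu$-almost every group is discrete.

If the $M_i$ are compact, consider the points with injectivity radius at least $\delta$ which lie within distance $R$ of an excluded fiber. Their volume is bounded in terms of $\delta$, $R$ and $A$, so their proportion tends to $0$. In either case $\mu(\cK)=1$.
\end{proof}

Suppose that for almost every $N\in\cK$ we are given a subharmonic function $\varphi_N$ on $\widetilde D$, defined up to an additive constant and smooth at the regular values of $p$. Suppose that it depends measurably and $G$-equivariantly on $N$. Call the family {\it tame\/} if $d\varphi_{N_n}/dh_n$ stays bounded whenever $(N_n,h_n)\to(N,h)$, on fibers converging to a smooth fiber of $h$.

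\begin{lemm}\label{lem:average}
In a tame family, $\varphi_N$ is harmonic for almost every $N$.
\end{lemm}

\begin{proof}
Let $(N_n,h_n)\to(N,h)$. Each point of $D$ is the center of a small disc whose other points are regular values. After subtracting constants, the $\varphi_{N_n}$ are bounded on an annulus around the center, and hence bounded above inside it. So the plurisubharmonic functions $\varphi_{N_n}\circ p_n$ are bounded in $L^1_{\rm loc}(B)$ modulo constants. Since $\cK$ is compact, this bound is uniform in $N$.

Convolve $\varphi_N\circ p$ with a radial bump function. The result $U_N$ is subharmonic on $B$, and its derivatives of each positive order are uniformly bounded. The derivative of $U_N$ at $o$ along a geodesic is a bounded function of $N$. The second derivative is its derivative along a one-parameter subgroup of $G$, so it has integral zero. Summing over an orthonormal basis gives $\int\Delta U_N(o)\,d\mu=0$. By invariance, $\Delta U_N\equiv0$ for almost every $N$, and the lemma follows.
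\end{proof}

\section{Deformations which preserve the fibers}\label{sec:hodge}

\subsection{}\label{sec:vhs}
Let $N\in\cK$. We write $t$ for a local coordinate on $\widetilde D$ and for its pullback, and $F=F_t$ for the fiber.

Let $\cF^0\fg$ and $\cF^1\fg$ be the bundles of projective vector fields vanishing to order at least $1$ and $2$ at the given point. They make the flat bundle $\fg$ a polarized real variation of Hodge structure of weight $0$. Block decomposition of matrices identifies its Hodge bundles $\fg^{-1},\fg^0,\fg^1$ with $T,\End T,\Omega$. The $\End T$ block of an element of $\cF^0\fg$ differs by a scalar from the linear part of the vector field. Up to sign, the Higgs field in the direction $v$ is ${\rm ad}(v)$, and the block of $[v,s]$ is $v\otimes s$ for $s\in\Omega$.

Over the regular values of $p$, the spaces $\cH_t=H^1(F_t,\fg)$ form a polarized real variation of weight $1$, see \cite{Z} and \cite{Si}. We write $\cH=\cH^2\oplus\cH^1\oplus\cH^0\oplus\cH^{-1}$, with $\overline{\cH^k}=\cH^{1-k}$, and $\cF^k$ for the Hodge filtration. Here
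$$
\cH^2=H^0(F,K_F\otimes\Omega),\qquad\cH/\cF^0=H^1(F,T).
$$
The polarization $\varpi$ is given by the cup product and the trace form. The Hodge norm is the $L^2$ norm of the harmonic representative. Let $\nabla_t$ and $\theta$ be the Gauss--Manin connection and the Higgs field in the direction $\partial_t$.

A class $\alpha\in\cF^1$ is represented by a closed form whose $(1,0)$ part $b$ has values in $\cF^0\fg$ and whose $(0,1)$ part has values in $\cF^1\fg$. Let $L(\alpha)$ be the composite of the $\End T$ block of $b$ with $dt$. Now $\cH^1$ is the first hypercohomology of $\fg^1\to K_F\otimes\fg^0$. This bundle map is injective, with image $K_F\otimes\Hom(T,T_F)$. So $L$ induces an isomorphism $\cH^1\to H^0(F,K_F\otimes\Omega)=\cH^2$.

Let $v$ be a smooth lift of $\partial_t$. For $s\in\cH^2$, the $(1,0)$ part of $\theta s$ has block $\pm v\otimes s$ modulo $\Hom(T,T_F)$. Thus $L(\theta s)=\pm s$. Projecting the block of the harmonic representative to the normal line of $F$, we obtain
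\begin{equation}\label{eq:higgs}
\theta:\cH^2\xrightarrow{\ \sim\ }\cH^1,\qquad\|\theta s\|^2\geqslant\int_F|dt|^{-2}|s|^2 .
\end{equation}

\subsection{}
We say that $\alpha\in H^1(N_0,\fg)$ {\it preserves the fibers\/} if, for every smooth fiber $F$, it is killed by
$$
H^1(F,\fg)\to H^1(F,T)\xrightarrow{dt}H^1(F,\cO_F).
$$
Let $W=W_N$ be the complex span of the real classes which preserve the fibers. It is a trivial flat subbundle of $\cH$. Smooth fibers and their holonomy vary continuously with $N$, so $W_N$ and the objects built from it below depend measurably on $N$.

\begin{theo}\label{th:vanishing}
For $\mu$-almost every $N$, we have $W_N=0$.
\end{theo}

The proof takes up the rest of this section. It begins with a theorem of the fixed part, in the manner of Filip's for the Kontsevich--Zorich cocycle \cite{F}.

We use the local invariant cycle theorem in the following form. For a projective map from a manifold to a disc, and coefficients in a polarized variation of Hodge structure, each monodromy invariant class on a smooth fiber extends to a neighborhood of the central fiber. This is a consequence of the decomposition theorem \cite{Sai}, \cite{Sab}. It applies to $p$, since $K$ is relatively ample. With Lemma~\ref{lem:noinv} and the Leray spectral sequence, it identifies $H^1(N_0,\fg)$ with the space of single-valued flat sections of $\cH$.

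\begin{lemm}\label{lem:fixed}
For almost every $N$, the bundle $W$ is a subvariation of Hodge structure of $\cH$.
\end{lemm}

\begin{proof}
Let $\varphi=\log\|\alpha_1\wedge\dots\wedge\alpha_k\|$ for a basis $(\alpha_j)$ of $W$, and let $\Pi$ be the orthogonal projection onto $W$. Write the flat connection as $\nabla^u+\Psi$, with $\nabla^u$ unitary and $\Psi=\theta\,dt+\theta^*d\bar t$. The form $\Psi$ is coclosed for $\nabla^u$. Since $W$ is flat, $d\varphi=-\tr(\Pi\Psi)$ and $(1-\Pi)\nabla^u\Pi=-(1-\Pi)\Psi\Pi$. Hence
$$
\Delta\varphi=2|(1-\Pi)\Psi\Pi|^2 .
$$
The $\alpha_j$ are represented by smooth forms on $N_0\backslash B$, and the fibers have constant area. So $\varphi$ is locally bounded above, and it is subharmonic on all of $\widetilde D$. It is tame, because $\theta$ stays bounded under smooth convergence. By Lemma~\ref{lem:average}, for almost every $N$ the projection $\Pi$ is $\nabla^u$-parallel and commutes with $\theta$ and $\theta^*$.

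Let $W'$ and $\Pi'$ be the transforms of $W$ and $\Pi$ under an element close to $1$ of the circle which defines the Hodge decomposition. That element is $\nabla^u$-parallel and rescales $\theta$ and $\theta^*$, so $\Pi'$ is flat. Then $\Pi':W\to W'$ is a real flat isomorphism, and $W'$ is spanned by real single-valued flat sections. These preserve the fibers, since that condition involves only the $\cH^{-1}$ component. Therefore $W'=W$.
\end{proof}

From now on $N$ is as in Lemma~\ref{lem:fixed}. Having trivial monodromy, $W$ extends to a polarized variation of Hodge structure on all of $\widetilde D$, by \cite[Corollary 4.11]{Sch}. We write $W^k$ and $\cF^kW$ for its Hodge bundles and filtration.

\begin{prop}\label{prop:split}
There is a canonical holomorphic map $r:\cF^0W\to\cF^1W/\cF^2W$ on all of $\widetilde D$, whose restriction to $\cF^1W$ is the natural projection. Its norm stays bounded whenever $(N_n,h_n)\to(N,h)$, on fibers converging to a smooth fiber of $h$.
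\end{prop}

We prove this in \S\S\ref{sec:inflection}--\ref{sec:retraction}. Let $S$ be the preimage under $p$ of a small disc, in which only the central fiber $F_0$ may be singular. It need not be reduced. Let $\widetilde S$ be the preimage of $S$ in $B$.

\subsection{}\label{sec:inflection}
The sheaves $R^1p_*\cO$ and $R^1p_*T$ are torsion-free. For the first, this follows from $h^0(\cO_{F_0})=1$, see \cite[III.11]{BHPV}. For the second, $S$ is weakly pseudoconvex and $\Omega$ is Nakano positive. So $H^k(S,K\otimes\Omega)=0$ for $k>0$ by Nakano's theorem \cite[VIII.5]{Dem}. Hence $H^1(F_0,K\otimes\Omega)=0$, and dually $H^0(F_0,T)=0$. Thus multiplication by $t$ is injective on $H^1(S,T)$.

Let $\partial^2$ denote the Hessian in affine coordinates on $B$, and put
$$
q=\partial^2t|_{T_F}.
$$
A projective change of coordinates alters $\partial^2t$ by a symmetric product with $dt$. So $q$ is a well-defined holomorphic quadratic differential on each smooth fiber. The Levi-Civita connection has Christoffel symbols $\delta^k_j\partial_lf+\delta^k_l\partial_jf$, where $f=-\log(1-|x|^2)$, and so it gives the same $q$. The zeros of $q$ are the inflection points of $F$, where its second fundamental form vanishes.

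We now define the variation of $q$ along a holomorphic section $\alpha=\sum a_j(t)\alpha_j$ of $\cF^0W$. Let $c_j$ be cocycles representing the basis $(\alpha_j)$. The class of $\sum a_jc_j$ in $H^1(S,T)$ vanishes on the smooth fibers, and so it vanishes. Hence there is a holomorphic vector field $V$ on $\widetilde S$ with periods $\sum a_j(t)c_j(\gamma)$. In the same way, since $\alpha_j$ preserves the fibers, there is a holomorphic function $\kappa_j$ on $\widetilde S$ with periods $dt(c_j(\gamma))$. Put $\kappa=\sum a_j'(t)\kappa_j$ and
\begin{equation}\label{eq:deltaq}
\delta q(\alpha)=\bigl(dt\circ\partial^2V-\kappa\,\partial^2t\bigr)\big|_{T_F}.
\end{equation}
A projective change of coordinates alters $\partial^2V$ by a symmetric product with the identity, so this expression is also projectively invariant.

The expression vanishes for the pair $V=a(t)Y$, $\kappa=a'(t)\,dt(Y)$ with $Y\in\fg$. Indeed, let $e\in T_F$. Then $\partial^2Y(e,e)$ is proportional to $e$, so that
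$$
dt\bigl(\partial^2(aY)(e,e)\bigr)=a'\,\partial^2t(e,e)\,dt(Y).
$$
The periods of $(V,\kappa)$ are sums of such pairs. Therefore $\delta q(\alpha)$ descends to the fibers of $S$.

We need another formula for it on a smooth fiber $F$. Put $m=\dv V-\kappa$. Let $x$ be a local parametrization of $F$ in affine coordinates, and let dots denote derivatives. Then $dt(\ddot x)=-q$, and $\dot x\wedge(\cdot)$ is a nonzero multiple $k\,dt$ of $dt$. Expanding $\dot V$ and $\ddot V$ gives
\begin{equation}\label{eq:alongF}
k\,\delta q(\alpha)=\dot V\wedge\ddot x+\dot x\wedge\ddot V-m\,\dot x\wedge\ddot x .
\end{equation}
Let $\mathcal A$ be the quotient bundle of $\fg$ given by $Y\mapsto(Y(x),\dv Y(x))$. It is an extension of $T$ by $\cO$. The pair $(V,m)$ is a holomorphic section of $\mathcal A$ over the preimage of $F$, and its periods are the images of $\sum a_j(t)c_j(\gamma)$. Since $H^0(F,\mathcal A)=\C$, these periods determine it up to adding a constant to $m$. Thus $\delta q(\alpha)$ modulo $\C q$ depends linearly on the value $\alpha(t)$ alone.

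\subsection{}
Let $\eta$ be a smooth $\dbar$-closed $(0,1)$-form on $S$ with values in $T$, and $y$ a smooth function with $dt(\eta)=\dbar y$. On a smooth fiber, $\eta-\dbar(yv)$ has values in $T_F$. For a holomorphic quadratic differential $Q$ on $F$, put
$$
\langle Q,(\eta,y)\rangle=\int_FQ\cdot\bigl(\eta-\dbar(yv)\bigr).
$$

\begin{lemm}\label{lem:regular}
Suppose that $Q$ is defined on all smooth fibers of $S$, and that near every point of $S$ it is the restriction of a holomorphic symmetric $2$-tensor. Then $\langle Q,(\eta,y)\rangle$ is a holomorphic function of $t$ on the whole disc.
\end{lemm}

\begin{proof}
Let $b_j$ be the local tensors, and let $Z$ be the section of $K\otimes T\cong\Omega$ corresponding to $dt$. The local sections $s_j=b_j(Z,\cdot)$ of $K\otimes\Omega$ agree on $Z$. So $s_j-s_l=\lambda_{jl}\otimes dt$ away from the critical points. Since $|s_j|\leqslant C|dt|$, the sections $\lambda_{jl}$ of $K$ are locally bounded, and hence holomorphic everywhere.

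Gluing the $s_j$ by a partition of unity gives a smooth section $s$ with $\dbar s=\lambda\otimes dt$, where $\lambda$ is a smooth $\dbar$-closed $K$-valued $(0,1)$-form. Then $\chi=s(\eta)+y\lambda$ is a smooth $K$-valued $(0,1)$-form on $S$, and
$$
\dbar\chi=\lambda\wedge\dbar y+\dbar y\wedge\lambda=0.
$$
Near a smooth fiber, $\chi=s(\eta-\dbar(yv))+\dbar(s(yv))$. So the direct image of $\chi$ is $\pm\langle Q,(\eta,y)\rangle\,dt$ off the center. This direct image is a $\dbar$-closed current of type $(1,0)$ on the disc, and so it is a holomorphic form.
\end{proof}

The lemma applies to $q$ and, by \eqref{eq:deltaq}, to $\delta q(\alpha)$. Let $\xi$ denote the pair $(0,1)$, which represents the Kodaira--Spencer class up to sign. Then $\langle q,\xi\rangle$ is a nonzero constant. To see this, let $s$ be the Levi-Civita Hessian of $t$, viewed as a section of $K_F\otimes\Omega$. It restricts to $q$ on $T_F$. The formula for the Christoffel symbols gives $(\dbar s)(v)=\pm\ddbar f|_F$. By Stokes' formula, $\langle q,\xi\rangle=\pm2iA$.

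Each $\beta\in W$ gives a pair $(\eta,y)$, where $\eta$ represents its image in $H^1(S,T)$. The resulting class in $H^1(F,T_F)$ is well defined modulo that of $\xi$. For holomorphic sections $\alpha$ of $\cF^0W$ and $\beta$ of $W\otimes\cO$, we can therefore put
$$
P(\alpha,\beta)=\langle\delta q(\alpha),\beta\rangle-\frac{\langle\delta q(\alpha),\xi\rangle\,\langle q,\beta\rangle}{\langle q,\xi\rangle}.
$$
This does not depend on the choices, and it is $\cO$-bilinear. By Lemma~\ref{lem:regular} it is holomorphic on the whole disc. It vanishes for $\beta\in\cF^0W$, because $\eta$ is then exact on each smooth fiber.

\subsection{}\label{sec:retraction}
We compute $P(\alpha,\beta)$ on a smooth fiber when $\alpha\in\cF^1W$. Represent $\alpha$ on $F$ by a form as in \S\ref{sec:vhs}, and let $\sigma$ be a $\fg$-valued primitive of this form. As $\dbar\sigma$ has values in $\cF^1\fg$, the image $(V,m)=(\sigma(x),\dv\sigma(x))$ of $\sigma$ in $\mathcal A$ is holomorphic. So we may use it in \eqref{eq:alongF}.

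The vector field $b(\dot x)$ vanishes at $x$. Writing $\partial$ for the linear part at $x$ of a vector field, we find
$$
\dot V=\partial\sigma(\dot x),\qquad\ddot V=\partial\bigl(b(\dot x)\bigr)(\dot x)+\partial^2\sigma(\dot x,\dot x)+\partial\sigma(\ddot x).
$$
In \eqref{eq:alongF} the two terms in $\partial\sigma$ cancel the term in $m$, and $\partial^2\sigma(\dot x,\dot x)$ is proportional to $\dot x$. What remains is
$$
\delta q(\alpha)\equiv L(\alpha)|_{T_F}\pmod{\C q}.
$$
Since $L(\alpha)$ is a holomorphic section of $K_F\otimes\Omega$, its restriction to $T_F$ pairs to zero with $\xi$. It pairs with $\beta$ to give $\int_FL(\alpha)(\eta)=\pm\varpi(L(\alpha),\beta)$. Now use $\theta L(\alpha)\equiv\pm\alpha$ modulo $\cF^2$. With a fixed sign $\epsilon$, we get
\begin{equation}\label{eq:key}
P(\alpha,\nabla_t\beta)=\epsilon\,\varpi(\alpha,\beta)\qquad\text{for }\alpha\in\cF^1W,\ \beta\in\cF^0W .
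\end{equation}

For any $\alpha\in\cF^0W$, the expression $P(\alpha,\nabla_t\beta)$ is $\cO$-linear in $\beta\in\cF^0W/\cF^1W$. It does not depend on the coordinate $t$, because $\delta q$ transforms like $dt$. On the whole disc, $\varpi$ is a perfect pairing between $\cF^1W/\cF^2W$ and $\cF^0W/\cF^1W$. So we can define $r$ by
$$
\varpi(r(\alpha),\beta)=\epsilon\,P(\alpha,\nabla_t\beta).
$$
It is holomorphic, and by \eqref{eq:key} it restricts to the projection on $\cF^1W$.

Finally, on a smooth fiber $P$ is computed from harmonic representatives of $\alpha$ and $\beta$ by solving $\dbar$-equations in $\mathcal A|_F$ and in $\cO_F$. Both operators have a kernel of dimension one. So the elliptic estimates are uniform under smooth convergence of fibers, and $r$ stays bounded. This proves Proposition~\ref{prop:split}.\qed

\subsection{}
{\it Proof of Theorem~\ref{th:vanishing}.} Lift $r$ locally to a holomorphic projection $\cF^0W\to\cF^1W$. Composing the Gauss--Manin connection with this projection gives a holomorphic connection on $\cF^1W$. Two lifts give connections which differ by a form with values in $\Hom(\cF^1W/\cF^2W,\cF^2W)$, and such a form has trace zero. So we obtain a canonical holomorphic connection on $\det\cF^1W$ over all of $\widetilde D$. Let $e$ be a nonzero parallel section, and put $\varphi=-\log\|e\|$.

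By Griffiths' curvature formula, $\Delta\varphi$ is a positive multiple of $|\theta|_{W^1}|^2$. The Chern connection of $\det\cF^1W$ arises in the same way from the orthogonal projection. The two connections differ by $\tr(r\circ\theta|_{W^1})\,dt$, so $\varphi$ is tame by Proposition~\ref{prop:split}. Lemma~\ref{lem:average} now shows that $\theta(W^1)=0$ for almost every $N$.

Then $\cF^1W$ is a constant subspace of $W$. Its flat Hermitian form is definite on $W^2$ and has the opposite sign on $W^1$. So $t\mapsto W^2_t$ is a holomorphic map from $\widetilde D$ to the unit ball of a space of matrices, for the operator norm. Let $t$ be the standard coordinate on $\widetilde D$. Put $\lambda=(1-|t|^2)^{-1}$ if $\widetilde D$ is the disc, and $\lambda=0$ if it is $\C$. The Schwarz lemma, applied to this map and to $t:B\to\widetilde D$, gives
$$
\|\theta s\|\leqslant\lambda\|s\|\quad\text{for }s\in W^2,\qquad\text{and}\qquad|dt|^{-1}\geqslant\lambda .
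$$

Suppose that $W^2\neq0$. Comparing with \eqref{eq:higgs}, we find that $|dt|^{-1}=\lambda$ along a smooth fiber $F$. The induced metric on the normal bundle of $F$ is then flat. But $q$ has a zero on $F$, since $g\geqslant2$. At that point the second fundamental form vanishes, so the curvature of the normal bundle is negative by \eqref{eq:curv}. This is a contradiction, and $W^2=0$.

The isomorphism in \eqref{eq:higgs} respects the decomposition $\cH=W\oplus W^\perp$, so $W^1=0$ as well. As $W$ is real, $W=0$.\qed

\section{Finiteness of fibrations}\label{sec:proof}

\subsection{}
{\it Proof of part\/ {\rm(a)} of the Main Theorem.} Suppose that there is a sequence of pairwise nonconjugate fiber groups $N_i$ of genus $g$. Wang's theorem \cite{Wa} states that the lattices of bounded covolume in $G$ form finitely many conjugacy classes. So a subsequence satisfies the assumptions of \S\ref{sec:limits}. By Lemma~\ref{lem:measure} and Theorem~\ref{th:vanishing}, there is a limit $(N,h)$ with $W_N=0$. After conjugating and passing to a subsequence, $(N_i,h_i)\to(N,h)$.

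A smooth fiber $F$ of $h$ is a smooth limit of fibers of $h_i$. So the holonomy $\rho:\pi_1(F)\to N_0$ is a limit of surjections $\rho_i:\pi_1(F)\to N_i$. By Lemma~\ref{lem:relations}, these factor through $N_0$ for large $i$. At most one of them is conjugate to $\rho$. Conjugate the pairs $(\rho_i,h_i)$ by elements tending to $1$, so that $\rho_i$ lies in a slice transverse to the orbit of $\rho$. Along a subsequence,
$$
\rho_i(\gamma)=\exp\bigl(\varepsilon_ic(\gamma)+o(\varepsilon_i)\bigr)\rho(\gamma),\qquad\varepsilon_i\to0,
$$
where $c$ is a real cocycle on $N_0$ which is not a coboundary.

Since $h_i$ is invariant under $\rho_i$, we have, locally uniformly on $B$,
$$
\varepsilon_i^{-1}\bigl(h_i-h_i\circ\rho(\gamma)\bigr)\longrightarrow dh(c(\gamma))\circ\rho(\gamma).
$$
Restrict this to the preimage in $B$ of any smooth fiber $F'$. The cocycle $\gamma\mapsto dh(c(\gamma))$ is then a limit of coboundaries of holomorphic functions. As $H^1(F',\cO)$ is Hausdorff, its class there is zero. So $c$ preserves the fibers, which contradicts $W_N=0$.\qed

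\subsection{}
{\it Proof of parts\/ {\rm(b)} and\/ {\rm(c)}.} Let $N$ be a fiber group and $\bar\Gamma$ its normalizer in $G$. The identity component of the closed group $\bar\Gamma$ centralizes $N$, so it is trivial by Lemma~\ref{lem:noinv}. Thus $\bar\Gamma$ is discrete. It contains the lattice of every fibration with fiber group $N$, so it is a cocompact lattice.

The surface $N\backslash B$ has finitely many proper fibrations of genus $g$. If it is not compact, the fibers are its maximal compact connected analytic subsets. If it is compact, the fibers have bounded degree, and their numerical class determines the fibration. Two fibrations with lattices $\Gamma,\Gamma'\subset\bar\Gamma$ which induce the same fibration of $N\backslash B$ have the common pullback $(\Gamma\cap\Gamma')\backslash B$. With (a), this proves (b).

Let $X$ be covered by curves of geometric genus at most $g$. By the Schwarz lemma they satisfy $K_X\cdot C\leqslant3(g-1)$. Choose an irreducible algebraic family of them which covers $X$, with general member $C$. If $C^2>0$, the Hodge index theorem gives $K_X^2\leqslant9(g-1)^2$, and Wang's theorem leaves finitely many $X$. If $C^2=0$, the general members are disjoint and are the fibers of a fibration of genus at most $g$. Then $\pi_1(X)$ is conjugate into one of the finitely many groups $\bar\Gamma$. This proves (c).\qed

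\subsection{}
{\it Proof of the Corollary.} By Wang's theorem, $K_{X_i}^2=3c_2(X_i)\to\infty$. By (c), the genus $g_i$ of any fibration on $X_i$ tends to infinity. The inequality $c_2(X_i)\geqslant4(b_i-1)(g_i-1)$ of \cite[III.11]{BHPV} then gives $b_i/c_2(X_i)\to0$.

Let $\epsilon_i$ be the Seshadri constant of $K_{X_i}$ at a very general point. By Hwang and Keum \cite{HK}, if $\epsilon_i^2<\frac34K_{X_i}^2$, then $X_i$ has a fibration whose general fiber satisfies $K_{X_i}\cdot F=\epsilon_i$. So no subsequence of $(\epsilon_i)$ is bounded.\qed

\begin{thebibliography}{BHPV}

\bibitem[ABB+]{ABB} Ab\'ert, M., Bergeron, N., Biringer, I., Gelander, T., Nikolov, N., Raimbault, J., Samet, I., On the growth of $L^2$-invariants for sequences of lattices in Lie groups, Ann. of Math. 185 (2017), 711--790.

\bibitem[BHPV]{BHPV} Barth, W., Hulek, K., Peters, C., Van de Ven, A., Compact complex surfaces, second edition, Springer, 2004.

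\bibitem[BSS]{BSS} Baykur, R. \.I., Stipsicz, A. I., Szab\'o, Z., Small Lefschetz fibrations on the BMY line, arXiv:2610.02261.

\bibitem[BS]{BS} Biringer, I., Souto, J., A finiteness theorem for hyperbolic 3-manifolds, J. London Math. Soc. 84 (2011), 227--242.

\bibitem[CV]{CV} Calabi, E., Vesentini, E., On compact, locally symmetric K\"ahler manifolds, Ann. of Math. 71 (1960), 472--507.

\bibitem[CSW]{CSW} Calegari, D., Sun, H., Wang, S., On fibered commensurability, Pacific J. Math. 250 (2011), 287--317.

\bibitem[CKY]{CKY} Cartwright, D., Koziarz, V., Yeung, S.-K., On the Cartwright-Steger surface, J. Algebraic Geom. 26 (2017), 655--689.

\bibitem[CLM]{CLM} Cheetham-West, T., Lee, H., Miller, N., Finiteness of closed arithmetic hyperbolic surface bundles, arXiv:2609.28188.

\bibitem[DM]{DM} Deligne, P., Mostow, G. D., Commensurabilities among lattices in $\PU(1,n)$, Annals of Mathematics Studies 132, Princeton, 1993.

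\bibitem[Dem]{Dem} Demailly, J.-P., Complex analytic and differential geometry, online book, 2012.

\bibitem[DPP]{DPP} Deraux, M., Parker, J. R., Paupert, J., New nonarithmetic complex hyperbolic lattices II, Michigan Math. J. 70 (2021), 133--205.

\bibitem[F]{F} Filip, S., Semisimplicity and rigidity of the Kontsevich--Zorich cocycle, Invent. Math. 205 (2016), 617--670.

\bibitem[G]{G} Gelander, T., Kazhdan--Margulis theorem for invariant random subgroups, Adv. Math. 327 (2018), 47--51.

\bibitem[HK]{HK} Hwang, J.-M., Keum, J., Seshadri-exceptional foliations, Math. Ann. 325 (2003), 287--297.

\bibitem[Ka]{Ka} Kapovich, M., On normal subgroups in the fundamental groups of complex surfaces, arXiv:math/9808085.

\bibitem[Ko]{Ko} Kobayashi, S., Hyperbolic complex spaces, Springer, 1998.

\bibitem[KM]{KM} Koziarz, V., Mok, N., Nonexistence of holomorphic submersions between complex unit balls equivariant with respect to a lattice and generalizations, Amer. J. Math. 132 (2010), 1347--1363.

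\bibitem[KY]{KY} Koziarz, V., Yeung, S.-K., Stability of the Albanese fibration on the Cartwright-Steger surface, arXiv:2001.02141.

\bibitem[Li]{Li} Livn\'e, R., On certain covers of the universal elliptic curve, thesis, Harvard University, 1981.

\bibitem[Sab]{Sab} Sabbah, C., Polarizable twistor $\mathcal D$-modules, Ast\'erisque 300 (2005).

\bibitem[Sai]{Sai} Saito, M., Modules de Hodge polarisables, Publ. RIMS 24 (1988), 849--995.

\bibitem[Sch]{Sch} Schmid, W., Variation of Hodge structure: the singularities of the period mapping, Invent. Math. 22 (1973), 211--319.

\bibitem[Si]{Si} Simpson, C., Higgs bundles and local systems, Publ. Math. IH\'ES 75 (1992), 5--95.

\bibitem[Wa]{Wa} Wang, H.-C., Topics on totally discontinuous groups, in Symmetric spaces, Dekker, 1972, 459--487.

\bibitem[We]{We} Weil, A., Remarks on the cohomology of groups, Ann. of Math. 80 (1964), 149--157.

\bibitem[X]{X} Xiao, G., $\pi_1$ of elliptic and hyperelliptic surfaces, Internat. J. Math. 2 (1991), 599--615.

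\bibitem[Z]{Z} Zucker, S., Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric, Ann. of Math. 109 (1979), 415--476.

\end{thebibliography}
\end{document}
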